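\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sparse $q$-hypergeometric series]{Sparse $q$-hypergeometric series are partial theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Euler's pentagonal number theorem, in Rogers's false theta identities, and in the formulas for mock theta functions outside the unit disc, a $q$-hypergeometric series collapses to a series with quadratic exponents. We prove that no other collapse of this size is possible. If a $q$-hypergeometric series with integer coefficients, in any number of summation variables, has boundedly many terms between consecutive squares, then it is a polynomial plus a finite sum of partial theta functions. For coefficients of polynomial growth it suffices that there be $O(\sqrt X)$ terms up to $q^X$. This is an analogue of the Serre--Stark theorem in which no modularity is assumed.
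\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sparse $q$-series}
Write $(a)_n=(a;q)_n:=\prod_{j=0}^{n-1}(1-aq^j)$. Two classical identities, due to Euler and to Rogers, are
\begin{align}
\sum_{n\ge0}\frac{(-1)^nq^{\frac{n(n+1)}2}}{(q)_n}&=1-q-q^2+q^5+q^7-\cdots=\sum_{n\in\Z}(-1)^nq^{\frac{n(3n+1)}2},\label{euler}\\
\sum_{n\ge0}\frac{(-1)^nq^{\frac{n(n+1)}2}}{(-q)_n}&=1-q+q^2-q^5+q^7-\cdots=\sum_{n\ge0}q^{\frac{n(3n+1)}2}\left(1-q^{2n+1}\right)=:\psi(q).\label{rogers}
\end{align}
Each left side is a signed count of partitions, in which only about $\sqrt X$ of the first $X$ coefficients survive. The series \eqref{euler} is essentially a modular form, while \eqref{rogers} is only a sum of partial theta functions. Many further identities of this kind are known, from Ramanujan's ``lost'' notebook, from involutions on partitions, and from Bailey chains (see for instance \cite{Al,An,BKY,Wa}). Their surviving exponents always run through values of quadratic polynomials.

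For modular forms on congruence subgroups this is understood. Serre and Stark \cite{SS} showed that all forms of weight $1/2$ are combinations of unary theta series, and very sparse forms of other weights were treated by Ono and Robins \cite{OR} and Ono \cite{On}. These results rest on Hecke theory, which is not available for a general $q$-hypergeometric series. Nor does density zero alone force quadratic exponents, as the series of Andrews, Dyson, and Hickerson \cite{ADH} and of Lovejoy \cite{Lo} show.

\subsection{An example}
Ramanujan's mock theta function $f(q):=\sum_{n\ge0}q^{n^2}/(-q)_n^2$ also converges outside the unit disc. For $|q|<1$ one has
\begin{equation}\label{outside}
f\left(q^{-1}\right)+\frac1{(-q)_\infty^2}\sum_{n\ge0}(-1)^nq^{\frac{n(n+1)}2}=2\psi(q).
\end{equation}
Bringmann, Folsom, and Rhoades \cite{BFR} found formulas like \eqref{outside} for the universal mock theta functions $g_2$, $g_3$, and $K$. In each case, once a term containing an infinite product is removed, a sparse series remains, and special transformations identify it as a partial theta function. One may ask whether this outcome depends on those transformations, or whether it is forced. Could some other $q$-hypergeometric expression equal $\sum q^{n^3}$, or $\sum q^{\lfloor\sqrt2n^2\rfloor}$, or $\sum\pm q^{n^2}$ with signs that are not eventually periodic? We show that it cannot.

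\subsection{$q$-hypergeometric series and partial theta functions}
A \emph{monomial} is an expression $\zeta q^\beta$, with $\zeta$ a root of unity and $\beta\in\Q$. A \emph{$q$-hypergeometric sum} is a series
\begin{equation}\label{sum}
\sum_{n\in\N_0^r}q^{Q(n)}c_1^{n_1}\cdots c_r^{n_r}\prod_{j=1}^{r'}\left(a_j;q^{d_j}\right)_{\ell_j(n)}^{\pm1}.
\end{equation}
Here $Q$ is a rational quadratic form, the $c_i$ and $a_j$ are monomials, $d_j\in\Q_{>0}$, $a_j\notin q^{-d_j\N_0}$, and the $\ell_j$ are linear forms with coefficients in $\N_0$. For convergence we require the exponent of $q$ in $q^{Q(n)}\prod c_i^{n_i}$ to be $\gg|n|$ for large $n$. Let $\cH$ be the $\C$-algebra generated by all monomials and all sums \eqref{sum}. It contains the Nahm sums, the nonzero products $(a;q^d)_\infty^{\pm1}$ with $a$ a monomial, Ramanujan's mock theta functions, and each term of \eqref{outside}.

By a \emph{partial theta function} we mean a series
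\begin{equation}\label{pt}
\sum_{k\ge0}p(k)q^{n(k)}\in\Z[[q]],
\end{equation}
where $p$ and $n$ are integer-valued polynomials and $\deg n=2$. Periodic signs and full unary theta series are obtained by taking finite sums. Every series \eqref{pt} lies in $\cH$, since
\[
\sum_{k\ge0}\binom{k+j}jq^{n(k)}=\sum_{k_0,\dots,k_j\ge0}q^{n(k_0+\cdots+k_j)}.
\]
For $F=\sum a(n)q^n$, put $\mathcal N_F(X):=\#\{n\le X:a(n)\ne0\}$.

\begin{theorem}\label{main}
Let $F=\sum a(n)q^n\in\cH\cap\Z[[q]]$. The following are equivalent.
\begin{enumerate}
\item $F$ is a polynomial plus a finite sum of partial theta functions.
\item The number of $n$ with $a(n)\neq0$ between consecutive squares is bounded.
\item The $a(n)$ have polynomial growth, and $\liminf_{X\to\infty}\mathcal N_F(X)/\sqrt X<\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $F=\sum a(n)q^n\in\cH\cap\Z[[q]]$.
\begin{enumerate}
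\item[(a)] If $\sum_{n\le X}a(n)^2\ll\sqrt X$, then $F$ is a polynomial plus a $\Z$-linear combination of series $\sum_{k\ge0}q^{n(k)}$ with $\deg n=2$.
\item[(b)] If the $a(n)$ have polynomial growth and $F$ is not a polynomial, then $\mathcal N_F(X)\gg\sqrt X$.
\item[(c)] If $F=\sum\chi(n)q^{n^2}$, then $\chi$ is eventually a quasi-polynomial.
\end{enumerate}
\end{corollary}

Part (a) is the analogue of the Serre--Stark theorem. Part (b) says that \eqref{euler} is as sparse as possible. In particular $\sum\pm q^{n^3}$, $\sum\pm q^{2^n}$, and $\sum_{p\text{ prime}}\pm q^{p^2}$ lie outside $\cH$ for every choice of signs.

\begin{remark}
We do not know whether the growth condition can be dropped from (3). Condition (2) needs none.
\end{remark}

The paper is organized as follows. In \S\ref{tools} we collect the tools we need. In \S\ref{trans} we prove a transformation law for every element of $\cH$, and in \S\ref{vor} we deduce a Voronoi-type formula for its coefficients. In \S\ref{sparse} we combine this formula with the linear independence of square roots to prove Theorem \ref{main} and Corollary \ref{cor}.

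\section{Analytic tools}\label{tools}
Throughout, $e(x):=e^{2\pi ix}$ and $q=e(\tau)$, with $\tau$ in the upper half-plane $\HH$. We use Euler's expansions
\begin{equation}\label{exp}
\frac1{(c)_\infty}=\sum_{k\ge0}\frac{c^k}{(q)_k}\quad(|c|<1),\qquad (c)_\infty=\sum_{k\ge0}\frac{(-c)^kq^{\frac{k(k-1)}2}}{(q)_k}.
\end{equation}

For $\re b>0$ and $|\im y|<\frac12\re(b+b^{-1})$, Faddeev's quantum dilogarithm is
\[
\Phi_b(y):=\exp\int_{\R+i0}\frac{e^{-2iyt}}{4\sinh(bt)\sinh(t/b)}\frac{dt}t.
\]
It continues meromorphically in $y$ and satisfies (see \cite{Fa} and the appendix of \cite{AK})
\[
\Phi_b\left(y-\tfrac i2b^{\pm1}\right)=\left(1+e^{2\pi b^{\pm1}y}\right)\Phi_b\left(y+\tfrac i2b^{\pm1}\right),\qquad\Phi_b(y)\Phi_b(-y)=\Phi_b(0)^2e^{\pi iy^2}.
\]
Put $\delta:=b-b^{-1}$ and $\psi_b(w):=\Phi_b(i\delta/2)/\Phi_b(iw+i\delta/2)$. This function is holomorphic for $\re w>-\re b$, and
\begin{equation}\label{psi}
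\psi_b(0)=1,\qquad\frac{\psi_b(w)}{\psi_b(w-b)}=1-e(bw),\qquad\frac{\psi_b(w+b^{-1})}{\psi_b(w)}=1-e(w/b).
\end{equation}
The integral is bounded for $\re y\le0$ in closed substrips. Together with the inversion formula and \eqref{psi}, this gives, for $|b|>\frac34$ and $-\re b<\re w<3\re b$,
\begin{equation}\label{psibound}
\psi_b(w)\ll e^{c|b||w|},
\end{equation}
with $c$ absolute and the implied constant locally bounded in $(b,\re w)$.

Next we recall the formal classification of difference systems, due to Turrittin and Praagman (see \cite{Im,Pr}). If $C\in\mathrm{GL}_r(\C((1/x)))$, then there are $p\ge1$ and $\widehat P\in\mathrm{GL}_r(\C((x^{-1/p})))$ such that
\begin{equation}\label{formal}
\begin{gathered}
\widehat P(x+1)^{-1}C(x)\widehat P(x)=Y(x+1)Y(x)^{-1},\\
Y(x)=\bigoplus_je^{\kappa_j(x)}x^{R_j},\qquad\kappa_j(x)=\lambda_jx\log x+\sum_{h=1}^p\kappa_{j,h}x^{h/p},
\end{gathered}
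\end{equation}
with $\lambda_j\in\frac1p\Z$ and constant matrices $R_j$. The \emph{exponents} $\kappa_j$ are determined by $C$ modulo $2\pi i\Z x$.

We also use four classical results.
\begin{itemize}
\item (P\'olya--Carlson.) A series in $\Z[[q]]$ which converges for $|q|<1$ and continues across an arc of $|q|=1$ is rational.
\item (Kahane \cite{Ka}.) Suppose that $S\subset\Z$ has $o(L)$ points in intervals of length $L\to\infty$, uniformly. Then $\sum_{n\in S}|c_n|^2\ll_{S,I}\int_I|\sum_{n\in S}c_ne(nx)|^2dx$ for every interval $I$.
\item (Hilbert, see \cite{Se}.) An irreducible polynomial of degree at least $2$ over $\Q(k)$ acquires a rational root only for a set of integers $k$ of density zero.
\item (Pell, Siegel, see \cite{Se}.) If $g\in\Q[x]$ is squarefree of degree at least $2$, then $g(n)$ is a rational square for only $O(\log X)$ integers $|n|\le X$.
\end{itemize}

Finally, a \emph{log-power series} is a formal sum $\sum c_{\alpha,l}x^\alpha\log^lx$, over $\alpha\in\C$ and $l\in\N_0$, which for each $N$ has finitely many terms with $\re\alpha\ge-N$. The \emph{level} of a term is $(\re\alpha,l)$, and levels are ordered lexicographically.

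\begin{lemma}\label{logpower}
Let $E\subset\N$ have positive upper density.
\begin{enumerate}
\item[(a)] A nonzero finite sum $\sum_{\gamma\in\R}c_\gamma k^{i\gamma}$ does not tend to $0$ along $E$. Hence log-power expansions along $E$ are unique.
\item[(b)] If $m:E\to\Z$ has a log-power asymptotic expansion, then $m$ agrees with a polynomial in $\Q[k]$ for all large $k\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $X_j\to\infty$ along which $E$ has positive density and each $X_j^{i\gamma}$ has a limit $\xi_\gamma$. If the sum tended to $0$, then the analytic function $\sum c_\gamma\xi_\gamma y^{i\gamma}$ would vanish on a subset of $(0,1)$ of positive measure.

(b) Let $\widehat m$ be the expansion. We induct on an integer $N\ge0$ exceeding every $\re\alpha$ in $\widehat m$. If $N=0$, then $m\to0$, so $m$ is eventually $0$. Otherwise, by pigeonhole, there is $h\ge1$ such that $E\cap(E-h)$ has positive upper density. By induction and (a), $\widehat m(k+h)-\widehat m(k)\in\Q[k]$. Thus $\widehat m=g+c$ with $g\in\Q[k]$ and $c\in\C$. Since $m-g$ has bounded denominators and tends to $c$, it eventually equals $c$.
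\end{proof}

\section{A transformation law}\label{trans}
In this section we study the functions
\[
F_k(\tau):=F\left(\frac\tau{k\tau+1}\right)\qquad(k\in\N_0,\ F\in\cH).
\]
Let $\cK$ be the field of germs of meromorphic functions along $[0,\infty)\subset\C$. Let $\cP$ be the field of meromorphic functions on $\HH$ having a positive integer period, and let $\cK\cP$ be its $\cK$-span. Relations over $\cK$ are understood on the part of a neighborhood of $[0,\infty)$ lying in $\HH$.

\begin{theorem}\label{qm}
Let $F\in\cH$. After replacing $q$ by a suitable power of $q$, the functions $F_k$ span a finite-dimensional $\cK$-subspace of $\cK\cP$.
\end{theorem}

We reduce this to a single family. Let $A$ be a symmetric integer $r\times r$ matrix with $n^TAn\ge0$ on $\N_0^r$. For $\im s_i>0$ define
\[
U(s;\tau):=\sum_{n\in\N_0^r}t_n,\qquad t_n:=\frac{e\left(\frac12(1+\tau)n^TAn+s\cdot n\right)}{(q)_{n_1}\cdots(q)_{n_r}}.
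\]
Write $1+\tau=b^2$. For a large constant $C$, let $\Omega$ be the domain given by $|b|>\frac34$, $|\arg b|<\frac\pi8$, and $|s|<C|b|^2$.

\begin{theorem}\label{nahm}
The function $U$ continues meromorphically to $\C^r\times\HH$, and the functions $U(s+m\tau;\tau)$, $m\in\Z^r$, span a finite-dimensional space over $\C(q^{1/2},e(s_1),\dots,e(s_r))$. Moreover, there are finitely many holomorphic functions $\rho_m$ on $\Omega$ such that
\begin{equation}\label{law}
U\left(\frac s{1+\tau};\frac\tau{1+\tau}\right)=\sum_m\rho_m(s,\tau)\,U(s+m\tau;\tau)\qquad(\im\tau>0).
\end{equation}
\end{theorem}

\begin{remark}
These are forms of holomorphic quantum modularity in the sense of Garoufalidis and Zagier \cite{GZ}. Garoufalidis and Wheeler \cite{GW} predicted that property for all proper $q$-hypergeometric modules, and proved it for ${}_r\phi_{r-1}$ and other examples using integrals of $\Phi_b$ (see also \cite{GRW}). The use of $\Phi_b$ below comes from their work. We need arbitrary multiple sums, so we give a direct proof.
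\end{remark}

\begin{proof}[Proof of Theorem \ref{nahm}]
We begin with the counting argument of \cite{WZ}. Fix $d$ values of $m$, and let $j$ range over $\{0,\dots,J\}^r$. The term of $e(j\cdot s)U(s+m\tau;\tau)$ containing $e(s\cdot n)$ is $t_n$ times a Laurent polynomial in $q^{n_1},\dots,q^{n_r}$ of degree $O_A(J)+O_m(1)$. If $d$ exceeds a constant depending on $A$, and $J$ is large, these $d(J+1)^r$ polynomials are dependent over $\C(q^{1/2})$. This gives finite-dimensionality. Taking the $m$ to be multiples of $(1,\dots,1)$ gives a recurrence which continues $U$.

\emph{Step 1: interpolation.} Let $t_n'$ be the $n$th term on the left of \eqref{law}, and set
\[
\Psi(w):=e\left(-\tfrac12w^TAw-b^{-1}s\cdot w\right)\prod_{i=1}^r\psi_b(w_i).
\]
Since $b\delta=\tau$ and $\delta/b=\tau/(1+\tau)$, \eqref{psi} gives $t_n'=\Psi(n\delta)t_n$. With $e_i$ the unit vectors, define
\begin{align*}
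S_if(w)&:=f(w+b^{-1}e_i),\\
V_if(w)&:=(1-e(bw_i))\,e\left(-b(Aw)_i+\tfrac12b^2A_{ii}-s_i\right)f(w-\delta e_i).
\end{align*}
These $2r$ operators commute, because $A$ is symmetric and integral. By \eqref{psi},
\begin{equation}\label{SV}
S_i\Psi=V_i\Psi.
\end{equation}
The multiplier in $V_i$ equals $t_{n-e_i}/t_n$ at $w=n\delta$, and vanishes there if $n_i=0$. Hence, for absolutely convergent sums,
\begin{equation}\label{tele}
\sum_nt_n\cdot((V_i-1)f)(n\delta)=0.
\end{equation}

\emph{Step 2: a difference equation.} Call $f(s,b,w)$ \emph{moderate} on a product of intervals $\prod I_i$, depending on $b$, if it is holomorphic for $(s,b)\in\Omega$ and $\re w_i\in I_i$, and $f\ll e^{c|b||w|}$ there. Here $c$ depends only on $f$, and the implied constant is locally bounded in $(s,b,\re w)$. Put
\[
I^0:=(-\re b,3\re b),\qquad I^1:=I^0\cap(I^0+\re\delta),\qquad I_-:=I\cap(I-\re b^{-1}).
\]
Both $I^0$ and $I^1$ contain $[0,\re b^{-1}]$. By \eqref{psibound}, $\Psi$ is moderate on $(I^0)^r$.

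Let $I\in\{I^0,I^1\}$. We claim that every $f$ which is moderate with $i$th interval $I_-$ equals $(S_i-1)g$, with $g$ moderate with $i$th interval $I$. Suppress the other variables, and put $B(w):=\cos^{2h}(\pi bw)$ with $h\in\N$ large in terms of $c$. For $0<\re w<\re b^{-1}$, let
\[
g(w):=bB(w)\int_{i\R}\frac{f(v)}{B(v)}\,\frac{dv}{1-e(b(w-v))}.
\]
Moving the contour slightly continues $g$ past both edges of this strip, and the residue at $v=w$ gives $g(w+b^{-1})-g(w)=f(w)$. This equation continues $g$ to all of $I$, and $g$ is moderate. The construction preserves invariance under $S_j$ for $j\ne i$.

\emph{Step 3: reduction to a Laurent polynomial.} Consider exterior forms in symbols $\xi_1,\dots,\xi_r,\eta_1,\dots,\eta_r$ with moderate coefficients. The $i$th interval for the coefficient of a given monomial is $I=I^1$ if $\eta_i$ occurs in it and $I=I^0$ otherwise, and it is replaced by $I_-$ if $\xi_i$ occurs. Put
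\[
d_\xi:=\sum_i\xi_i(S_i-1),\qquad d_\eta:=\sum_i\eta_i(V_i-1),\qquad d:=d_\xi+d_\eta.
\]
Then $d^2=0$. A $d_\xi$-closed form of positive $\xi$-degree is $d_\xi$-exact. Indeed, if it involves only $\xi_1,\dots,\xi_i$, then its coefficients are $S_j$-invariant for $j>i$, and Step 2 removes $\xi_i$ without introducing those $\xi_j$.

By \eqref{SV}, the $r$-form $\Psi\bigwedge_i(\xi_i+\eta_i)$ is $d$-closed. The part of top $\xi$-degree of a $d$-closed form is $d_\xi$-closed. So by subtracting $d$-exact forms we can lower the $\xi$-degree until we reach a closed form $\rho\,\eta_1\wedge\cdots\wedge\eta_r$. Comparing coefficients of $\eta_1\wedge\cdots\wedge\eta_r$ gives
\[
\Psi=\rho+\sum_i(V_i-1)f_i
\]
with moderate $f_i$, and closedness gives $S_i\rho=\rho$ for all $i$. By the growth bound, $\rho=\sum_m\rho_me(b\,m\cdot w)$ is a finite sum.

Now take $|b|=1$ with $\arg b>0$ small, and $\im s_i>\frac12$. Then $\delta$ is small and purely imaginary, so the points $n\delta$ lie in all our strips and the sums converge absolutely. By \eqref{tele}, $\sum t_n'=\sum t_n\rho(n\delta)$, which is \eqref{law}. The general case follows by analytic continuation.
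\end{proof}

\begin{proof}[Proof of Theorem \ref{qm}]
The conclusion holds for monomials and is preserved by sums and products, so let $F$ be given by \eqref{sum}. Replacing $q$ by any sufficiently divisible power, we may assume that $Q$ and the $d_j$ are integral. Since $(a;q^d)_n=\prod_{z^d=a}(z;q)_n$, we may take $d_j=1$. Multiply and divide the summand by $\prod(q)_{n_i}$, and include the new numerators among the factors $(a_j)_{\ell_j(n)}$.

Multiply each $c_i$ and $a_j$ by $e(u_h)$, using a separate variable $u_h$ for each. This gives a function $F(u;\tau)$, holomorphic near $\{0\}\times\HH$, with $F(0;\tau)=F(\tau)$. For large $\im u_h$, write $(a)_\ell=(a)_\infty/(aq^\ell)_\infty$ and expand all infinite products by \eqref{exp}. This expresses $F(u;\tau)$ as a product of functions
\[
U_{\alpha,\beta}(u;\tau):=U(\alpha+\beta\tau+u;\tau),
\]
for various matrices $A$ and sets of variables $u_h$, where $\alpha$ and $\beta$ have entries in $\frac1M\Z$ for some $M$. The identity persists by continuation. Each $U_{\alpha,\beta}$ has period $2M$ in $\tau$.

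Let $\mathcal O$ be the ring of holomorphic germs along $\{0\}\times[0,\infty)$. The map $\gamma(u,\tau):=(\frac u{1+\tau},\frac\tau{1+\tau})$ acts on $\mathcal O$, and \eqref{law} shows that
\[
U_{\alpha,\beta}\circ\gamma\in\sum_m\mathcal O\,U_{\alpha,\alpha+\beta+m}.
\]
Thus each $F\circ\gamma^k$ is an $\mathcal O$-combination of functions periodic in $\tau$. By Theorem \ref{nahm}, there is also a number $d$ such that any $d$ of the $F\circ\gamma^k$ satisfy a nontrivial relation over $\mathcal O$.

Restrict to a generic line $u=\eps v$. Taking constant terms in the Laurent expansions in $\eps$ gives $F_k\in\cK\cP$. Dividing a relation by the largest power of $\eps$ that divides all its coefficients, and setting $\eps=0$, shows that any $d$ of the $F_k$ are dependent over $\cK$.
\end{proof}

\section{Series of polynomial growth}\label{vor}
In this section $F=\sum a(n)q^n\in\cH\cap\Z[[q]]$ has coefficients of polynomial growth. We first describe $F$ near $q=1$.

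\begin{theorem}\label{regular}
Rescale $q$ as in Theorem \ref{qm}. For some $x_0$ there is a finite decomposition
\begin{equation}\label{decomp}
F(\tau)=\sum_j\omega_j(x)\sum_{m\in\Z}g_j(m)e(-(m+v_j)x),\qquad x=1/\tau,
\end{equation}
valid for $\re x>x_0$ and $-1<\im x<0$. Here $v_j\in[0,1)$, and the $g_j(m)$ have polynomial growth. The $\omega_j$ are holomorphic for $\re x>x_0$, $|\im x|<1$, and have log-power expansions there. The expansions belonging to a given value of $v_j$ are linearly independent.
\end{theorem}

For a finite set $\mathcal V\subset\R$, let
\[
\Sigma:=\{\sigma\in\R\setminus\{0\}:\sigma^2\in\mathcal V+\Z\}.
\]
A \emph{$\Sigma$-series} is a distribution $\sum_{\sigma\in\Sigma}c(\sigma)e(\sigma t)$ with $c(\sigma)$ of polynomial growth. Its \emph{spectrum} is the set where $c(\sigma)\ne0$. Let $\mathcal D_J$ be the set of $\phi\in C_c^\infty(\R)$ orthogonal to all polynomials of degree less than $J$.

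\begin{theorem}\label{voronoi}
There are a finite set $\mathcal V$ and a log-power series $\sum\mu_{\alpha,l}(t)\,t^\alpha\log^lt$, whose coefficients $\mu_{\alpha,l}$ are $\Sigma$-series, with the following properties.
\begin{enumerate}
\item[(a)] For each $N$ there is $J$ such that, for each $\phi\in\mathcal D_J$, as $T\to\infty$,
\begin{equation}\label{vf}
\sum_na(n)\phi(\sqrt n-T)=\sum_{\re\alpha\ge-N}\int\mu_{\alpha,l}(t)\,t^\alpha\log^lt\ \phi(t-T)\,dt+O\left(T^{-N}\right).
\end{equation}
\item[(b)] If all $\mu_{\alpha,l}$ vanish, then $F$ continues across an arc of $|q|=1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{regular}]
\emph{Step 1: descent.} Let $\cK_\infty\supset\cK$ be the field of functions meromorphic near some ray $[L,\infty)$. We claim that elements $f_i\in\cK\cP$ which are dependent over $\cK_\infty$ are dependent over $\cK$. Write $f_i=\sum_jw_{ij}P_j$ with $w_{ij}\in\cK$ and with as few $P_j\in\cP$ as possible. Suppose the $P_j$ were dependent over $\cK_\infty$, and take a shortest relation, with one coefficient equal to $1$. Translating it by a common period and subtracting shows that its coefficients are periodic. They therefore extend along all of $\R$, and one $P_j$ could be eliminated. So the $P_j$ are independent over $\cK_\infty$. A relation among the $f_i$ is thus a relation among the rows of $(w_{ij})$, and the claim follows.

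\emph{Step 2: the minimal equation.} Assume $F\ne0$. Put $H(x):=F(1/x)$ for $\im x<0$, so that $F_k(\tau)=H(x+k)$. By Theorem \ref{qm}, for large $|x|$ there is a nontrivial relation
\begin{equation}\label{min}
\sum_{k=0}^rc_k(x)H(x+k)=0
\end{equation}
with the $c_k$ meromorphic at $\infty$. Take $r$ minimal, so that $c_0c_r\ne0$. The vector $\mathbf H:=(H(x),\dots,H(x+r-1))^T$ satisfies $\mathbf H(x+1)=C(x)\mathbf H(x)$, with $C$ the companion matrix. Apply \eqref{formal}. For a long enough truncation $P$ of $\widehat P$,
\[
P(x+1)^{-1}C(x)P(x)=Y(x+1)Y(x)^{-1}+\mathcal E(x),\qquad\mathcal E(x)=O\left(x^{-N}\right).
\]

\emph{Step 3: no exponent grows.} Work in a half-strip $\re x>x_0$, $|\im x|<1$. There $\re\kappa_j(x)=\re\kappa_j(\re x)+O(1)$. Order the blocks so that $\re\kappa_1$ is eventually largest on the real axis. Each $\re(\kappa_1-\kappa_j)$ is then eventually nondecreasing there, so
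\[
\|Y(x+k)Y(x)^{-1}\|\ll|x+k|^c\left|e^{\kappa_1(x+k)-\kappa_1(x)}\right|\qquad(k\ge0),
\]
where $c$ denotes constants independent of $N$. As in Levinson's method, consider the equation
\begin{equation}\label{lev}
\ell(x)Y(x)=e_1^T+\sum_{k\ge0}\ell(x+k+1)\mathcal E(x+k)Y(x+k)
\end{equation}
for a holomorphic row vector $\ell$. For $N$ and $x_0$ large it is a contraction in the norm $\sup|x|^{-c}\|e^{\kappa_1}\ell\|$. Its solution satisfies $\ell=e_1^TY^{-1}+O(|e^{-\kappa_1}||x|^{c-N})$, so $\ell\ne0$. By \eqref{lev}, the function $\ell P^{-1}\mathbf H$ has period $1$.

Suppose that $\re\kappa_1(x)\to+\infty$. Then $\ell$ decays faster than any power of $x$. Since the $a(n)$ have polynomial growth, $H(x)\ll(|x|^2/|\im x|)^c$. Hence $\ell P^{-1}\mathbf H=0$. Replacing $x$ by $x+k$ with $k>x_0$ gives a relation among $F_k,\dots,F_{k+r-1}$ whose coefficients are holomorphic near $\tau\in(0,\infty)$. By Step 1 these functions are dependent over $\cK$, contrary to the minimality of $r$. Therefore every $\re\kappa_j(x)$ is bounded above as $x\to+\infty$.

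\emph{Step 4: the exponents are linear and imaginary.} Since the $a(n)$ are real, $H(x)=\overline{H(-\overline x)}$. The minimal equation inherits this symmetry. So the set of exponents is stable under the reflection which conjugates coefficients and substitutes $e^{\pi i}x$ for $x$. It is also stable under $x\mapsto e^{2\pi i}x$.

Step 3 gives $\lambda_j\le0$ for all $j$, and reflection changes the sign of $\lambda_j$, so all $\lambda_j$ vanish. In the same way all $\re\kappa_{j,p}$ vanish. Suppose that $\kappa_{j,h}\ne0$ with $h<p$ maximal. The numbers $\kappa_{j,h}e(mh/p)$, for $m$ modulo $p$, have real parts at most $0$ and sum to $0$. Thus $\kappa_{j,h}\in i\R$. By reflection, also $\overline{\kappa_{j,h}}e^{\pi ih/p}\in i\R$, which is impossible. Hence we may take $\kappa_j=-2\pi iv_jx$ with $v_j\in[0,1)$.

\emph{Step 5: conclusion.} We can now solve \eqref{lev} with any unit vector in place of $e_1$. This gives a matrix $\mathcal L=Y^{-1}+O(|x|^{c-N})$ such that $W:=P\mathcal L^{-1}$ satisfies $W(x+1)=C(x)W(x)$. For two large values of $N$, the quotient of the resulting matrices $W$ is periodic and tends to the identity, so they coincide. Thus $W\sim\widehat PY$.

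The vector $W^{-1}\mathbf H$ has period $1$ and is $O(|\im x|^{-c})$, so its Fourier coefficients have polynomial growth. The first entry of $\mathbf H=W\cdot W^{-1}\mathbf H$ is \eqref{decomp}. Independence holds because a formal solution of a companion system is determined by its first entry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{voronoi}]
Replacing $q$ by a power only rescales $t$, so we may use \eqref{decomp}. Regard $F$ as a periodic distribution on $\R$. On $(0,1/x_0)$ it is given by \eqref{decomp}, and $F(-\tau)=\overline{F(\tau)}$. The left side of \eqref{vf} equals
\[
\int F(\tau)h(\tau)\,d\tau,\qquad h(\tau):=\int2t\,\phi(t-T)e(-t^2\tau)\,dt.
\]
Put $\eta:=\frac1{10}$. Integration by parts gives $h^{(j)}(\tau)\ll_B T^{2j+1}(1+T|\tau|)^{-B}$ for every $B$. Since $\phi\in\mathcal D_J$, Taylor's theorem gives $h^{(j)}(\tau)\ll T^{2j+1-\eta J}$ for $|\tau|\ll T^{-1-\eta}$. The distribution $F$ has finite order. So for large $J$ we may insert a smooth even cutoff $\theta(\tau)$ to the range $T^{-1-\eta}\ll|\tau|\ll T^{-1+\eta/3}$, with error $O(T^{-N})$.

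For $t=T+O(1)$ and $u:=m+v_j$, we must then evaluate the integrals
\[
2t\int_0^\infty\theta(\tau)\,\omega_j(1/\tau)\,e\left(-u/\tau-t^2\tau\right)d\tau
\]
and their complex conjugates. If $u\le0$ or $u>T^\eta$, there is no stationary point, and each integration by parts gains a factor $O(T^{\eta-1}(1+|u|)^{-1})$. These terms are negligible in total. For $0<u\le T^\eta$ we may raise the upper cutoff to $T^{-1+\eta}$, by the decay of $h$. Substituting $\tau=y\sqrt u/t$ gives
\[
2\sqrt u\int_0^\infty\theta\left(\frac{y\sqrt u}t\right)\omega_j\left(\frac t{y\sqrt u}\right)e\left(-t\sqrt u\left(y+y^{-1}\right)\right)dy.
\]
The cutoff equals $1$ near the stationary point $y=1$, and $t/\sqrt u\gg T^{1-\eta}$. Insert the expansion of $\omega_j$ and apply stationary phase. Uniformly in $u$, and to any order in $T$, we obtain $e(-2t\sqrt u)$ times a log-power series in $t$, each of whose coefficients has polynomial growth in $u$. Multiply by $g_j(m)$, sum, and integrate against $\phi(t-T)$. The frequencies with $u>T^\eta$ may be restored, since $\phi$ is smooth. This proves (a), with $\mathcal V=\{4v_j\}$.

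If some $g_j(m)\ne0$ with $u=m+v_j>0$, then $\sum_{i:v_i=v_j}g_i(m)\omega_i$ has a nonzero expansion. Each of its terms $x^\alpha\log^lx$ of top level produces a nonzero multiple of $t^{\alpha-1/2}\log^lt\ e(-2t\sqrt u)$. The conjugate integrals contribute only positive frequencies. So if all $\mu_{\alpha,l}$ vanish, only $m\le0$ occur in \eqref{decomp}. The right side then converges for $|\im x|<1$, which proves (b).
\end{proof}

\section{Sparse series}\label{sparse}
In this section we prove the following form of the implication (3)$\Rightarrow$(1), and deduce Theorem \ref{main} and Corollary \ref{cor}.

\begin{theorem}\label{precise}
Let $F=\sum a(n)q^n\in\cH\cap\Z[[q]]$ have coefficients of polynomial growth, and suppose that $D:=\liminf\mathcal N_F(X)/\sqrt X<\infty$. Then $F$ is a polynomial plus finitely many series \eqref{pt}, each satisfying $a(n(k))=p(k)\ne0$ on a set of $k$ of positive upper density. If $D=0$, then $F$ is a polynomial.
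\end{theorem}

The key is a property of $\Sigma$-series. Let $G$ be the compact character group of the $\Q$-span of $\Sigma$, with Haar probability measure. For $\nu=\sum c(\sigma)e(\sigma t)$ and $\chi\in G$, put
\[
\nu^\chi:=\sum c(\sigma)\chi(\sigma)e(\sigma t).
\]
For $\chi_T(\sigma):=e(\sigma T)$ this is $\nu(t+T)$. Call $\nu$ \emph{$D$-sparse} if, for each $L>0$, the distribution $\nu^\chi$ vanishes on $(0,L)$ with probability at least $1-DL$.

Let $M$ be a common denominator of $\mathcal V\cap\Q$. For squarefree $d\in\N$, put $\delta_d:=M/\sqrt d$. Each $\sigma\in\Sigma$ with $\sigma^2\in\Q$ lies in exactly one of the lattices $\delta_d^{-1}\Z$. Let $\nu_d$ be the part of $\nu$ with spectrum in that lattice. It has period $\delta_d$.

\begin{proposition}\label{comb}
If $\nu$ is $D$-sparse, then $\nu=\sum_d\nu_d$, the sum is finite, and each derivative $\nu_d'$ has discrete support.
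\end{proposition}

\begin{remark}
Treating the square classes in a Voronoi series as independent random variables is an idea used by Heath-Brown \cite{HB} for the divisor problem. Proposition \ref{comb} is also in the spirit of the theorem of Lev and Olevskii \cite{LO} on quasicrystals, which does not apply here because $\Sigma$ is not uniformly discrete.
\end{remark}

\begin{proof}[Proof of Proposition \ref{comb}]
We may assume that $D>0$. Let $\mathbb K:=\Q(\mathcal V)$, and divide $\Sigma$ into classes according to the image of $\sigma^2$ in $\mathbb K^\times/\mathbb K^{\times2}$. By Kummer theory, the $\Q$-spans of the classes form a direct sum. Since $\mathbb K$ is finitely generated, it contains only finitely many quadratic extensions of any subfield. In particular, there is $h$ such that each class meets at most $h$ of the lines $\Q\sqrt d$.

Let $E$ be the set of $\sigma$ in a given class with $\sigma^2\notin\Q$. We claim that $\sum_{\sigma\in E}|\sigma|^{-1}<\infty$. Fix an irrational $v\in\mathcal V$. The numbers $\sigma^2=v+n$ with $\sigma\in E$ lie in finitely many square classes of $\Q(v)$. If $v$ is transcendental, each of these contains at most one $v+n$. If $v$ is algebraic, we take norms and apply the theorem of Pell and Siegel, finding $O(\log X)$ values $n\le X$. This proves the claim.

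It follows that a $\Sigma$-series with spectrum in $E$ which vanishes on an interval is zero. To see this, fix $\sigma_0\in E$, and convolve with the infinite convolution of the uniform probability measures on $\{\pm\frac1{4\sigma}\}$, over $\sigma\in E$ with $|\sigma|>B$. For large $B$ this measure has arbitrarily small support. Its Fourier transform $\prod\cos(\pi z/2\sigma)$ vanishes at these $\sigma$, but not at $\sigma_0$. We obtain a trigonometric polynomial vanishing on an interval, so $c(\sigma_0)=0$.

Now let $\sigma_0$ be in the spectrum of $\nu$. Given a $\Q$-subspace not containing $\sigma_0$, choose $\chi\in G$ trivial on it with $\chi(\sigma_0)\ne1$. Replacing $\nu$ by $\nu^\chi-\nu$ removes that subspace from the spectrum, keeps $\sigma_0$, and at most doubles $D$. Apply this to the span of the other classes, and then to each line $\Q\sqrt d$ which meets the class of $\sigma_0$ and does not contain $\sigma_0$. After a final twist we obtain a series $\widetilde\nu\ne0$ which vanishes on an interval of length $L_0:=(2^{h+2}D)^{-1}$.

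If $\sigma_0^2\notin\Q$, then $\widetilde\nu$ has spectrum in $E$, which is impossible. So $\sigma_0\in\delta_d^{-1}\Z$ for some $d$. Suppose that $\delta_d<L_0$. Then $\widetilde\nu(t+\delta_d)-\widetilde\nu(t)$ has spectrum in $E$ and vanishes on an interval, so it is zero. Thus $\widetilde\nu$ is periodic and vanishes on more than a period, again a contradiction. Hence $\delta_d\ge L_0$, which leaves finitely many $d$.

Consequently $\nu^\chi=\sum_d\nu_d(t+u_d)$, where the $u_d\in\R/\delta_d\Z$ are independent and uniform. Fix $d$ and $L$. By Fubini's theorem, there is a set of $u$ of probability at least $1-DL$ on which the restriction of $\nu_d(t+u)$ to $(0,L)$ is constant. Differentiating at a non-isolated point $u$ of this set shows that $\nu_d'$ vanishes on $(u,u+L)$. Letting $L\to0$, we see that the support of $\nu_d'$ has at most $D\delta_d$ points per period.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
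Let $\Lambda:=\{\sqrt n:a(n)\ne0\}$, and choose $X_j\to\infty$ with $\#(\Lambda\cap[0,X_j])/X_j\to D$. \emph{Proportions} refer to the intervals $[0,X_j]$ as $j\to\infty$. Apply Theorem \ref{voronoi}.

Call a $\Sigma$-series $\mu$ \emph{tame} if $\mu=\sum_d\mu_d$ is a finite sum and each $\mu_d$ is locally a polynomial outside finitely many progressions $z+\delta_d\Z$. The progressions at which $\mu_d$ is not locally a polynomial are called \emph{singular}. Taylor expansion of $t^\alpha\log^lt$ gives the following.
\begin{itemize}
\item[$(*)$] If $\mu_{\alpha,l}$ is tame and $J$ is large, then $(\mu_{\alpha,l})_d$ contributes $O(T^{-N})$ to \eqref{vf} whenever $T+I$ misses its singular progressions. Here $I$ is a closed interval containing the support of $\phi$.
\end{itemize}

\emph{Step 1: every $\mu_{\alpha,l}$ is tame.} We use downward induction on the level $(a,l)$. The singular progressions of the finitely many terms of higher level form a set $Z'$ of finite density. Take $N>-a$ and $J$ large, and let $\nu_\gamma$ be the $J$th derivative of $\mu_{a+i\gamma,l}$. For $\phi\in C_c^\infty(0,L)$, apply \eqref{vf} to $\phi^{(J)}\in\mathcal D_J$. By $(*)$,
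\[
\sum_\gamma T^{i\gamma}\left\langle\nu_\gamma^{\chi_T},\phi\right\rangle\longrightarrow0
\]
along those $T$ for which $[T,T+L]$ misses $\Lambda\cup Z'$. These have proportion at least $1-D'L$, with $D'$ independent of $L$.

Pass to a subsequence on which each $X_j^{i\gamma}$ has a limit $\xi_\gamma$. By Weyl's criterion, $(T/X_j,\chi_T)$ equidistributes in $[0,1]\times G$. The functions $\chi\mapsto\langle\nu_\gamma^\chi,\phi\rangle$ are continuous. Using a countable dense set of $\phi$, we find that $\sum_\gamma\xi_\gamma y^{i\gamma}\nu_\gamma^\chi$ vanishes on $(0,L)$ for a set of $(y,\chi)$ of measure at least $1-D'L$. If, for a given $\chi$, this holds for a set of $y$ of positive measure, then each $\nu_\gamma^\chi$ vanishes on $(0,L)$. So each $\nu_\gamma$ is $D'$-sparse, and Proposition \ref{comb} completes the induction.

\emph{Step 2: there are at most $MD$ singular progressions in all.} Fix finitely many of them, and take $N$ so large that each occurs in a term with $\re\alpha>-N$. Let $T_k:=z+k\delta_d$ be one of them, and let $(a,l)$ be the highest level at which it occurs. Given $\eps>0$, choose $\phi\in\mathcal D_J$ supported in $(-\eps,\eps)$ such that the numbers
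\[
c_\gamma:=\left\langle(\mu_{a+i\gamma,l})_d,\phi(t-z)\right\rangle
\]
do not all vanish. Distinct progressions are disjoint with the same step, or have incommensurable steps. So for $k$ outside a set of density $O(\eps)$, the point $T_k$ is at distance more than $2\eps$ from the other singular progressions occurring in \eqref{vf}. For such $k$,
\[
\sum_na(n)\phi(\sqrt n-T_k)=T_k^a\log^lT_k\Big(\sum_\gamma c_\gamma(k\delta_d)^{i\gamma}+o(1)\Big).
\]
By Lemma \ref{logpower}(a), this vanishes only on a set of density zero. For the remaining $k$, the set $\Lambda$ meets $(T_k-\eps,T_k+\eps)$. These intervals are disjoint, also as the progression varies. Letting $\eps\to0$ gives $\sum\delta_d^{-1}\le D$, summed over the chosen progressions. Since $\delta_d\le M$, the claim follows. Let $Z$ be the union of all singular progressions.

\emph{Step 3: uncrowded points of $\Lambda$ lie near $Z$.} Fix $K\in\N$ and $\eps>0$. We claim that if $\lambda\in\Lambda$ is large and $[\lambda-\eps,\lambda+\eps]$ contains at most $K$ points of $\Lambda$, then this interval meets $Z$. Suppose not. For some $1\le m\le K$, the region
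\[
\frac{m\eps}{K+1}<|t-\lambda|\le\frac{(m+1)\eps}{K+1}
\]
misses $\Lambda$. For $0\le i<K$, choose a function in $\mathcal D_J$ which equals $t^i$ for $|t|\le\frac{m\eps}{K+1}$ and vanishes for $|t|\ge\frac{(m+1)\eps}{K+1}$. Only finitely many test functions are needed. By \eqref{vf} and $(*)$, with $N=K$ and $T=\lambda$,
\[
\sum_{|\sqrt n-\lambda|\le\frac{m\eps}{K+1}}a(n)(\sqrt n-\lambda)^i\ll\lambda^{-K}\qquad(0\le i<K).
\]
A linear combination with bounded coefficients gives $a(\lambda^2)\prod(\lambda-\lambda')\ll\lambda^{-K}$, where $\lambda'$ runs over the at most $K-1$ other points of $\Lambda$ in the sum. Since $|a(\lambda^2)|\ge1$ and $|\lambda-\lambda'|\gg\lambda^{-1}$, this is a contradiction.

\emph{Step 4: the exponents are quadratic.} Fix a singular progression $T_k=z+k\delta_d$. For large $K$, let $E_K$ be the set of $k\in\N$ such that $[T_k-1,T_k+1]$ contains at most $K$ points of $\Lambda$, and $T_k$ is at distance more than $2/K$ from the other singular progressions. The sets $E_K$ increase with $K$ and have proportion $1-O(1/K)$. For $k\in E_K$ put
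\[
C_k:=\{n:a(n)\ne0,\ |\sqrt n-T_k|\le1/K\},\qquad m_i(k):=\sum_{n\in C_k}a(n)n^i\in\Z.
\]
By Step 3, $\sqrt n=T_k+o(1)$ for $n\in C_k$. In particular, enlarging $K$ does not change $C_k$ for large $k\in E_K$.

Apply \eqref{vf} at $T=T_k$ to a function in $\mathcal D_J$ which is supported in $(-1/K,1/K)$ and equals $t^i$ near $0$. By $(*)$, only the components of period $\delta_d$ matter, and these are unchanged when $k$ is shifted. Since $N$ is arbitrary, $\sum_{n\in C_k}a(n)(\sqrt n-T_k)^i$ has a log-power expansion along $E_K$. By the binomial theorem, so does each $m_i(k)$. Lemma \ref{logpower}(b) shows that $m_i(k)$ agrees with a polynomial in $\Q[k]$ for large $k\in E_K$. This polynomial does not depend on $K$.

The Hankel matrix $(m_{i+j}(k))_{0\le i,j\le K}$ has rank $\#C_k$. Its entries are polynomials, so $\#C_k$ equals a constant $s$ for large $k\in E_K$. Its leading $s\times s$ block is invertible, and Cramer's rule expresses $\prod_{n\in C_k}(y-n)$ as the specialization of a fixed polynomial in $\Q(k)[y]$. By Hilbert's theorem, this polynomial splits over $\Q(k)$, say with roots $n_1(k),\dots,n_s(k)$. Solving a Vandermonde system gives $a(n_i(k))=p_i(k)$, with $p_i\in\Q(k)$.

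A rational function which is integral at infinitely many integers is a polynomial. Moreover, any given residue class meets $E_K$ infinitely often once $K$ is large. So the $n_i$ and $p_i$ are integer-valued polynomials. Since $\sqrt{n_i(k)}=T_k+o(1)$ along $E_K$, the $n_i$ are quadratic, and this relation holds along all $k$.

\emph{Step 5: the remainder.} Let $\Theta$ be the sum of the series $\sum_{k\ge k_0}p_i(k)q^{n_i(k)}$, over all $i$ and all singular progressions, with $k_0$ large. If $D=0$, then $\Theta=0$ by Step 2. The series $R:=F-\Theta$ lies in $\cH\cap\Z[[q]]$ and has coefficients of polynomial growth.

Suppose that $T$ is large, that $[T-2,T+3]$ contains at most $K$ points of $\Lambda$, and that distinct singular progressions stay more than $2/K$ apart there. By Steps 3 and 4, $R$ has no term $q^n$ with $\sqrt n\in[T,T+1]$. Such $T$ have proportion $1-O(1/K)$, and $K$ is arbitrary. Hence these gaps occur for a proportion $1$ of all $T$.

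Now apply Theorem \ref{voronoi} to $R$, and suppose that its log-power series is nonzero. At the top level, the argument of Step 1 with $L=1$ shows that each $\nu_\gamma^\chi$ vanishes on $(0,1)$ for almost all $\chi$, hence for all $\chi$ by continuity. So $\nu_\gamma=0$. Since $0\notin\Sigma$, the top level vanishes, a contradiction.

By Theorem \ref{voronoi}(b) and the P\'olya--Carlson theorem, $R$ is rational. Its coefficients satisfy a linear recurrence and have arbitrarily long runs of zeros, so $R$ is a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2), and (3) implies (1) by Theorem \ref{precise}. It remains to show that (2) forces polynomial growth. We may assume $F\ne0$ and rescale $q$. The relation \eqref{min} was obtained without any growth assumption, and it gives
\[
F(\tau)=\sum_{k=1}^r\widetilde c_k(\tau)F\left(\frac\tau{k\tau+1}\right)
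\]
for small $\tau\in\HH$, with the $\widetilde c_k$ meromorphic at $0$. Take a closed interval $I$ of small negative numbers. Near $I$ the $\widetilde c_k$ are bounded, and $\vartheta^2\le|k\tau+1|^{-2}\le2$ for some $\vartheta>1$.

The function $m(y):=\sum a(n)^2e^{-4\pi ny}$ is nonincreasing. For small $y$, Kahane's theorem and a change of variables give
\[
y\,m(y)\ll\iint_{I\times[y/\vartheta,\,y]}|F|^2\ll\iint_{[-1,0]\times[\vartheta y,\,2y]}|F|^2\ll y\,m(\vartheta y).
\]
Iterating gives $m(y)\ll y^{-c}$ for some $c$. Taking $y=1/n$ yields $a(n)^2\ll n^c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (b) is the last assertion of Theorem \ref{precise}. In (a) and (c), condition (3) of Theorem \ref{main} holds, so Theorem \ref{precise} applies. In (a), the mean square bound forces each $p$ to be constant. In (c), each $n(k)$ is a square on a set of positive upper density. By Hilbert's theorem it is the square of a linear polynomial, and the claim follows.
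\end{proof}

\end{document}
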